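\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\newcommand{\CR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bmu}{\bar\mu}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Mass drop and partial regularity for MCF]{Mass drop and partial regularity at every time for mean curvature flow of hypersurfaces}
\author{Claude}
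\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every time slice of an integral Brakke flow of $n$-dimensional hypersurfaces is smooth, with locally constant multiplicity, outside a closed set of Hausdorff dimension at most $n-1$. The bound is optimal, and neither unit density nor continuity of mass is assumed. It follows that mass can only drop by the loss of whole sheets. As an application, a closed embedded hypersurface has no mass drop at its first singular time $T$ unless its curvature grows at least like $\exp(c/(T-t))$.
\end{abstract}

\maketitle

\section{Introduction}

Let $U\subset\R^{n+1}$ be open, $n\ge2$, and let $(\mu_t)$ be an $n$-dimensional integral Brakke flow in $U$. Thus almost every $\mu_t$ is an integral varifold, its weak mean curvature $\vec H$ is locally in $L^2(\mu_t\,dt)$, and
\begin{equation}\label{brakke}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)\le\int_{t_1}^{t_2}\!\!\int-\phi|\vec H|^2+\lan\nabla\phi,\vec H\ran+\p_t\phi\;d\mu_t\,dt
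\end{equation}
for $t_1<t_2$ and all nonnegative test functions $\phi$. At every time $T$ the one-sided limits exist and satisfy $\mu_{T+}\le\mu_T\le\mu_{T-}$. If they differ, the flow has a \emph{mass drop} at $T$.

Let $\Theta$ be the Gaussian density and let $M_T=\{x:\Theta(x,T)>0\}$. This is the closed set of points which the flow reaches at time $T$. We call $x\in M_T$ \emph{regular} if, near $x$, the set $M_T$ is a smooth embedded hypersurface and $\mu_{T-}=m\,\CH^n\res M_T$ for an integer $m\ge1$. Our main result is the following. In it, $T$ may be the final time of the flow.

\begin{thm}\label{main}
For every integral Brakke flow of hypersurfaces and every time $T$, the points of $M_T$ which are not regular form a closed set of Hausdorff dimension at most $n-1$.

Moreover, every $x\in M_T$ outside a set of dimension at most $n-1$ has the following property. There are $r,c>0$ such that, for all $t<T$ close to $T$, the set $\spt\mu_t\cap B_r(x)$ lies within distance $e^{-c/(T-t)}$ of a graph with slope at most $1$ and curvature at most $1/r$.
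\end{thm}

Two crossing hyperplanes show that $n-1$ cannot be improved. The theorem determines the form of every mass drop. Recall that a flow is \emph{unit regular} if it is smooth in a space-time neighborhood of each point of density one.

\begin{thm}\label{drop}
Let $\Sigma_i$ be the components of the regular part of $M_T$, with multiplicities $m_i$. There are integers $0\le m_i'\le m_i$ such that
\[
\mu_{T-}=\sum_i m_i\,\CH^n\res\Sigma_i,\qquad \mu_{T+}=\sum_i m_i'\,\CH^n\res\Sigma_i .
\]
If the flow is unit regular, then $m_i=1$ implies $m_i'=1$. In particular, a unit regular flow has no mass drop at $T$ unless $\mu_{T-}$ contains a smooth open piece of multiplicity at least two.
\end{thm}

For embedded flows, the exponential rate in Theorem \ref{main} excludes such a piece unless the curvature is extremely large.

\begin{cor}\label{first}
Let $(M_t)_{0\le t<T}$ be a smooth mean curvature flow of closed embedded hypersurfaces in $\R^{n+1}$, with second fundamental form $\mathrm{II}$. Suppose that
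\[
\liminf_{t\nearrow T}\,(T-t)\log\max_{M_t}|\mathrm{II}|\le0 .
\]
Then, outside a closed set of dimension at most $n-1$, the flow extends smoothly and with multiplicity one to time $T$. No unit regular Brakke flow continuing it has a mass drop at $T$.
\end{cor}

This covers every polynomial blow-up rate, in every dimension. We do not prove Ilmanen's no mass drop conjecture \cite{Il} in full, since we do not exclude the exponentially fast collapse of two sheets onto an open set. Our results show that this collapse is the only obstruction.

Brakke \cite{Br} proved almost everywhere regularity under the assumptions of unit density and no sudden loss of mass; see also \cite{KT,E1}. Ecker \cite{E2} removed these assumptions at the first singular time when $n=2$. Metzger and Schulze \cite{MS} excluded mass drop for mean convex flows. Payne \cite{Pa} showed, for unit regular flows of unit density, that absence of mass drop is equivalent to multiplicity one almost everywhere in each time slice. For surfaces in $\R^3$ the multiplicity one conjecture was proved by Bamler and Kleiner \cite{BK}. For general Brakke flows, Liu and Workman \cite{LW} proved parabolic rectifiability.

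For stationary integral varifolds, smooth rectifiability is due to Brena, De Lellis and Franceschini \cite{BDF}. Almost everywhere regularity and the bound $n-1$ were proved recently by OpenAI \cite{O1,O2}, in all codimensions. Theorem \ref{main} contains the codimension one case of \cite{O2}, and we follow the plan of those papers: a signed comparison of mass and tilt, a center manifold glued from local solutions (compare \cite{DLS,BDF}), a frequency function, and dimension reduction. We use none of their results, and there are two new difficulties. First, the time slices have mean curvature only in $L^2$, so the signed excess theorem of \cite{O1} does not apply. Second, the heat equation has solutions which vanish on an open set at one time without vanishing earlier \cite{J}. Hence the frequency need not be bounded, and infinite order contact does not force the sheets to coincide before time $T$. What we prove instead is a nonlinear version of the space-like unique continuation theorem of \cite{AV}; compare also \cite{Po,EF}.

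\medskip\noindent
{\bf Outline}. In \S\ref{pr} we measure the flow against a smooth reference flow and derive a monotonicity formula of Weiss type \cite{We}. It has one term of uncertain sign, the difference between twice the mass excess and the tilt.

In \S\ref{se} we bound this term from above. The nonlinear part of the varifold is confined to a set of dimension less than $n-1$. We test the first variation with an almost monotone vector field which dilates two directions on that set. This field is built from the Monge--Amp\`ere equation, a tool used for divergence free tensors in \cite{Se,DT}. It gives a quantitative form of the rank constraints of \cite{DR}.

In \S\ref{arg} we show that, outside a set of dimension $n-1$, the flow has infinite order contact with smooth flows. We then use the Weiss formula as a Carleman estimate to spread this contact over a neighborhood. The consequences for mass drop are derived in \S\ref{md}.

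\section{Preliminaries}\label{pr}

All statements are local, and we take $T=0$. By Huisken's monotonicity formula we may assume bounded area ratios, and we compute Gaussian density ratios with a fixed cut-off. Constants depend on $n$, on the area bound and on the multiplicity $m$. We use that $\vec H$ is normal \cite[5.8]{Br}. The difference of the two sides of \eqref{brakke} is a nonnegative Radon measure $\gamma$ on space-time. After subtracting $\int\phi\,d\gamma$ on the right, \eqref{brakke} is an equality for test functions of any sign.

A \emph{reference} is a smooth family of graphs $\Sigma_t$ over a convex domain, whose derivatives of orders $1,\dots,k_0(n)$ are bounded by a small constant $K$. We write $f$ for its normal velocity minus its mean curvature, and call it \emph{exact} if $f=0$. The flow is \emph{$\eps$-close} to $\Sigma$ if its support in the cylinder under consideration lies within distance $\eps$ of $\Sigma_t$. We write $P_r=B_r\times(-r^2,0]$.

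We use these standard facts on graphical mean curvature flow \cite{EH,Li}. Solutions of bounded slope satisfy interior estimates of all orders. The difference of two solutions solves a linear uniformly parabolic equation. Entire graphs with small $C^k$ norm can be evolved, and the norm stays small. Finally:
\begin{itemize}
\item[(S)] On a round cylinder, a reference with small $f$ lies within $C\sup|f|$ of the exact solution with the same parabolic boundary values.
\end{itemize}

Let $(\pi,z)$ be Fermi coordinates about $\Sigma_t$, so that the Euclidean metric is $g_z+dz^2$. Define $J$ by $J\,dx=d\CH^n_\Sigma\,dz$, and put $\bmu=J\mu_t$. Write the unit normal of $\mu_t$ as $\nu=\nu_z\p_z-p$, with $\nu_z\ge0$ and $p$ tangent to $\Sigma$. Set
\[
q=1-\nu_z^2=(1+O(K|z|))|p|^2,\qquad h=\lan\vec H,\nu\ran-\p_\nu\log J .
\]
For a given integer $m\ge1$, the \emph{excess} and the \emph{tilt} are the measures
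\[
e=\pi_\#\bmu-m\,\CH^n\res\Sigma,\qquad Q=\pi_\#(q\bmu),\qquad A=\pi_\#(p\otimes p\,\bmu).
\]
The \emph{ratio} of a ball $B\subset\Sigma$ is $\pi_\#\bmu(B)/\CH^n(B)$. A dot denotes the time derivative at fixed $z$ along the normal motion of $\Sigma$. We define $a$ by $(d\CH^n_\Sigma)\dot{}=-a\,d\CH^n_\Sigma$. In the next lemma, brackets and $\bar\nabla$ refer to the product metric $g_0+dz^2$.

\begin{lem}\label{ident}
For compactly supported $X=Y+F\p_z$, with $Y$ tangent to $\Sigma$, and almost every $t$,
\begin{multline}\label{fv}
\int h\lan X,\nu\ran+\dv_\Sigma Y+\p_zF-\lan\bar\nabla_\nu X,\nu\ran\,d\bmu\\
=O(K)\int q|F|+|z||p|\big(|hY|+|\p_zY|+|p|(|Y|+|\nabla Y|)\big)\,d\bmu .
\end{multline}
For compactly supported $\Psi$, in the sense of distributions,
\begin{equation}\label{ev}
\frac d{dt}\int\Psi\,d\bmu=\int v(\p_\nu\Psi-h\Psi)+\dot\Psi-a\Psi+O(Kq)|\Psi|\,d\bmu-\int\Psi J\,d\gamma ,
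\end{equation}
where $v=h+\nu_z|\mathrm{II}|^2z+O\big(K|z|(|p|+|z|)+|f|\big)$.
\end{lem}

\begin{proof}
Apply the first variation formula to $JX$. By the definition of $J$ we have $\dv(JX)=J(\dv_\Sigma Y+\p_zF)$. Since $g_z-g_0=O(K|z|)$, passing to the product metric gives the errors in \eqref{fv}.

Let $B$ be the velocity field of the Fermi coordinates, and $v=\lan\vec H-B,\nu\ran$. Add the first variation of $\phi B$ to \eqref{brakke}. The integrand becomes
\[
v\big(\p_\nu\phi-\lan\vec H,\nu\ran\phi\big)+\dot\phi+\phi\big(\dv B-\lan\nabla_\nu B,\nu\ran\big).
\]
Take $\phi=J\Psi$. We have $\dot J+J\dv B=-aJ$, and $\lan\nabla_\nu B,\nu\ran=\frac12\dot g_z(p,p)=O(Kq)$. Finally, $\nabla\log J-B$ has vertical part $|\mathrm{II}|^2z+O(Kz^2+|f|)$ and horizontal part $O(K|z|)$.
\end{proof}

The cases $Y=0$ and $F=0$ of \eqref{fv} will be called the vertical and the horizontal identity. The vertical identity reads
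\begin{equation}\label{vert}
\int q\,\p_zF+\nu_z\,dF(p)+h\nu_zF\,d\bmu=O(K)\int q|F|\,d\bmu .
\end{equation}
If $Y$ does not depend on $z$, the horizontal identity gives
\begin{equation}\label{hor}
\Big|\int\dv Y\,de-\int\nabla Y:dA\Big|\le C\|Y\|_{C^1}\int|h||p|+K|z|q\,d\bmu .
\end{equation}

For an exact reference one has $(\p_t-\Delta)z^2\le Cz^2-q$ along the flow. A cut-off argument, the mean value inequality and the weighted monotonicity formula \cite[Chapter 4]{E1} give
\begin{equation}\label{mv}
\sup_{P_r}z^2+r^{-n}\iint_{P_r}q\le Cr^{-n-2}\iint_{P_{2r}}z^2 .
\end{equation}
Here the supremum and the integrals refer to the flow above the given cylinder. For a point $(x,t)$ of the support and $t_1<t$, they also give
\begin{equation}\label{fwd}
z^2(x,t)\le C\sup_{\spt\mu_{t_1}\cap B_r(x)}z^2+Ce^{-cr^2/(t-t_1)} .
\end{equation}

\begin{lem}\label{lip}
Fix a time at which $\mu$ is integral with $\vec H\in L^2$, and let $|z|\le1$, $r\le10$. Suppose that the concentric balls with radii between $r$ and $10r$ have ratio within $1/4$ of $m$. Then there are $1$-Lipschitz functions $z_1\le\dots\le z_m$ on $B_r$ and a set $Y_0\subset B_r$ such that, above $Y_0$, the varifold is the sum of their graphs, and
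\begin{equation}\label{lipest}
\CH^n(B_r\setminus Y_0)+\pi_\#\mu(B_r\setminus Y_0)+|2e-Q|(B_r)\le C\int_{\pi^{-1}B_{10r}}q^2+r^2h^2\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
We use the Lipschitz approximation of Brakke and Menne \cite[5.7]{Me}. Suppose that the mass ratio in a straight cylinder of radius $2r$ and infinite height is within $1/2$ of $m$, and is bounded in the cylinder of radius $6r$. Then the varifold is an $m$-valued graph with a prescribed small Lipschitz constant, off a set whose measure in the base and in the varifold is at most $C\mu(\mathsf B)$. Here $\mathsf B$ consists of the centers of balls $B$ of radius less than $4r$ with
\[
\|\delta\mu\|(B)>\delta\mu(B)^{1-1/n}\qquad\text{or}\qquad\int_B|\text{tilt}|\,d\mu>\delta\mu(B),
\]
for a fixed small $\delta$.

Apply this above the tangent plane of $\Sigma$ at the center. As $K$ is small, each such ball satisfies $\mu(B)\le C\int_Bq^2+r^2h^2$. Besicovitch's theorem then bounds $\mu(\mathsf B)$. Order the values, extend them, and rewrite the graphs in Fermi coordinates. Above $Y_0$ we have $\pi_\#(\nu_z\bmu)=m\CH^n$, and $2(1-\nu_z)-q=(1-\nu_z)^2\le q^2$. This bounds $2e-Q$.
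\end{proof}

Given $\eps$, we put $\kappa=\eps^\alpha$, where $\alpha=\alpha(n)>0$ is small.

\begin{lem}\label{const}
Let the flow be $\eps$-close to an exact reference. The following hold at distance at least $\kappa$ from the boundary of the cylinder, as $\eps\to0$.
\begin{itemize}
\item[(i)] Every time interval of length $\kappa^8$ contains a time at which the ratios of all balls of radius at least $\kappa^3$ are within $o(1)$ of one constant.
\item[(ii)] If these constants are within $b$ of $m$, then those ratios are within $b+o(1)$ of $m$ at all times.
\end{itemize}
\end{lem}

\begin{proof}
We have $\iint q\le\kappa^{-C}\eps^2$ by \eqref{mv}, and $\iint h^2\le\kappa^{-C}$ by \eqref{brakke}. So each such interval contains a time with $\int q+|h||p|\le\kappa^{-C}\eps$. By \eqref{hor}, the mollification of $\pi_\#\bmu$ at scale $\kappa^4$ then has gradient at most $\kappa^{-C}\eps$. This gives (i). Between two such times, the mass of a smoothed ball is trapped by the inequality $\frac d{dt}\mu_t(\phi)\le\mu_t(|\nabla\phi|^2/\phi)$. This gives (ii).
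\end{proof}

If the ratios in (ii) are within $1/4$ of $m$, we say that the flow \emph{has multiplicity $m$}. The constants in (i) can be read off from a larger cylinder. They can also be read off from the Gaussian density ratio at any point $(x,0)$ whose distance to the lateral boundary is much larger than $\sqrt{|t|}$. We do so without further comment.

\begin{lem}\label{fit}
Let the flow be $\eps$-close, with multiplicity $m$, to an exact reference $\Sigma$ on a unit cylinder. Put $Z(\phi)=\iint(\phi\circ\pi)\,z\,d\bmu\,dt$. On any cylinder compactly contained in the given one, the following hold.
\begin{itemize}
\item[(i)] $\iint(q+h^2)\,d\bmu\,dt+\int\|e\|\,dt+\|\gamma\|\le C\eps^2$.
\item[(ii)] Any other $\eps$-close exact reference is within $C_k\eps$ of $\Sigma$ in $C^k$. This holds up to the top time.
\item[(iii)] $|Z(\dot\phi+\Delta\phi+(|\mathrm{II}|^2-a)\phi)|\le C\eps^2\|\phi\|_{C^2}$.
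\item[(iv)] There is a $C\eps$-close exact reference, called a \emph{fit}, for which $|Z(\phi)|\le C\eps^2\|\phi\|_{C^k}$, with $k=k(n)$. Any two fits differ by at most $C\eps^{3/2}$ in $C^2$ on smaller common cylinders.
\end{itemize}
\end{lem}

\begin{proof}
(i) The tilt is bounded by \eqref{mv}. Lemma \ref{lip} with $r=\kappa^2$ gives $\|e\|\le C\int q+\kappa^4h^2$, integrated over a slightly larger set. Use \eqref{ev} with $\Psi=\phi^2$, and subtract the corresponding identity for $m\Sigma$. This bounds $\iint h^2+\|\gamma\|$ by $C\eps^2+C\kappa^4\iint h^2$ on a larger cylinder. Iterate $1/\alpha$ times.

(ii) The difference $u$ is at most $C\eps$ on the projected support, which is $C\kappa$-dense. By the interior gradient estimate, $\sup|u|\le C\eps+C\kappa\sup|u|$, with the last supremum over a larger cylinder. Iterate again, and use the linear equation for $u$.

(iii) Use \eqref{ev} with $\Psi=\phi z$. Apply \eqref{fv} to $\phi\,\p_z$ and to $z\nabla\phi$. By (i), this gives $\iint h\nu_z\phi=\iint z\Delta\phi+O(\eps^2)$. All other terms not listed in (iii) are at least quadratic.

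(iv) Let $\mathcal L=\p_t-\Delta-|\mathrm{II}|^2$ and let $\chi$ be a cut-off. By (iii) and duality, the solution of $\mathcal LZ_1=\chi\mathcal LZ$ with zero data satisfies $|Z_1(\phi)|\le C\eps^2\|\phi\|_{C^k}$. Where $\chi=1$, we have $Z-Z_1=m\bar u$ for a smooth Jacobi field $\bar u=O(\eps)$. Its normal graph has $f=O(\eps^2)$, so (S) gives an exact reference within $O(\eps^2)$ of it. Moving the reference by a height $u=O(\eps)$ changes $Z$ by $-mu+O(\eps^2)$. Hence this reference is a fit. For the same reason, two fits differ by $O(\eps^2)$ in a negative norm. Interpolate with (ii).
\end{proof}

We now construct the weight. Fix a point of $\Sigma_0$. Let $d$ be the intrinsic distance from it, carried to $\Sigma_t$ by the normal motion, and put $\mathsf d=d+\sqrt{|t|}$. For any fixed $j_0$ there is a kernel $\rho=(4\pi|t|)^{-n/2}e^{-\psi/|t|}$ with
\begin{equation}\label{kernel}
\psi=\tfrac14d^2+O(K|t|),\qquad\nabla^2\psi=\tfrac12g_0+O(K\mathsf d),\qquad\dot\rho+\Delta\rho-a\rho=O(K|t|^{j_0})\rho .
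\end{equation}
To see this, take $\psi=\sum_{i\le j_0+1}|t|^i\psi_i$ with $\psi_0=d^2/4$. The coefficients must solve transport equations $d\,\p_d\psi_i+(i-1)\psi_i=F_i$, where $F_i=O(K)$ is determined by the earlier ones and $F_1$ vanishes at the center. These have smooth solutions. We take $j_0=j_0(n)$ large, and then $k_0$ larger.

Put $\tau=-\log|t|$, and write $'$ for $d/d\tau$. Given a function $\beta(\tau)$ with $\beta z^2\ge-|t|$, and a cut-off $\chi$ on $\Sigma$, set
\[
\Psi=\rho\,e^{-\beta z^2/2|t|},\qquad w=h-\p_\nu\log\Psi=h-\frac{d\psi(p)}{|t|}+\frac{\beta\nu_zz}{|t|},
\]
\[
F=\int\chi\Psi\,d\bmu-m\int_\Sigma\chi\rho,\quad I=\int\chi\frac{z^2}{|t|}\Psi\,d\bmu,\quad D=\int\chi q\Psi\,d\bmu,\quad P=|t|\int\chi w^2\Psi\,d\bmu .
\]
Also put $\CE=q+|t|w^2+z^2/|t|$ and $\Xi=2+|\beta|+(\mathsf d^2+z^2)/|t|$.

\begin{lem}\label{weiss}
For bounded $|t|$, in the sense of distributions,
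\begin{gather}
F'\le-P-(\beta-\tfrac12)(D-\beta I)-\tfrac12\beta'I+\CR,\label{w1}\\
\Big|D-\beta I+\int\chi\nu_zzw\Psi\,d\bmu\Big|\le\CR ,\label{w2}
\end{gather}
where
\[
\CR=C\!\int\chi\Psi\big(K(\mathsf d+\Xi^C|z|)\CE+|tfw|\big)d\bmu+C\!\int\big(K|t|^{j_0}\chi+|\dot\chi|+|\nabla\chi|\big)\Xi^C\rho\,\big(d|e|+\CE\,d\bmu\big).
\]
If $\beta\equiv\frac12$, then also $I'\le2\sqrt{IP}+\CR$, with one more factor $\Xi$ in $\CR$.
\end{lem}

\begin{proof}
For $\varphi\ge0$, add \eqref{ev} for $\varphi\Psi$ and \eqref{fv} for $X=\varphi\bar\nabla\Psi$. This bounds $\frac d{dt}\int\varphi\Psi\,d\bmu$ by the errors of \eqref{fv} and \eqref{ev}, plus the integral against $\Psi\bmu$ of
\[
\varphi\Big[-w^2+\frac{\dot\Psi+\bar\Delta\Psi}\Psi-a-\bar\nabla^2\log\Psi(\nu,\nu)\Big]+w\,\p_\nu\varphi+\dot\varphi+\lan\bar\nabla\varphi,\bar\nabla\log\Psi\ran+(v-h)(\p_\nu\varphi-w\varphi).
\]
By \eqref{kernel}, $|t|$ times the square bracket equals
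\[
-|t|w^2-(\beta-\tfrac12)\Big(q-\frac{\beta z^2}{|t|}\Big)-\frac{\beta'z^2}{2|t|}+O\big(K(\mathsf d+|z|)q\big)+|t|\,\frac{\dot\rho+\Delta\rho-a\rho}{\rho}.
\]
Take $\varphi=\chi$ and subtract the derivative of $m\int_\Sigma\chi\rho$. Then the last term above, and the terms with $\dot\chi$ and $\nabla\chi\cdot\nabla\log\rho$, are integrated against $e$, up to $O(\beta z^2/|t|)$. This gives \eqref{w1}.

For $\beta=\frac12$ take $\varphi=\chi z^2/|t|$. Where $\chi=1$ we have $\dot\varphi+\lan\bar\nabla\varphi,\bar\nabla\log\Psi\ran=0$, which gives the bound for $I'$. Finally, \eqref{w2} is \eqref{vert} applied to $\chi z\Psi$.
\end{proof}

\section{The signed excess}\label{se}

For a union of graphs, the measure $\sigma=2e-Q$ is of higher order. For a varifold with necks it can be as large as $Q$. In this section we show that it is nevertheless almost nonpositive. Time plays no role. For stationary varifolds an inequality of this type, with a better rate, is \cite[Theorem 3.1]{O1}; see \cite[\S3]{O2} for the statement.

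\begin{thm}\label{signed}
Let $\kappa=e^{-L}$ with $L$ large. Let $\mu$ be an integral varifold with $\vec H\in L^2$ above the ball $B_{100}\subset\Sigma$. Assume that $K\le\kappa$ and $|z|\le\kappa$, that all balls of radius at least $1$ have ratio within $1/4$ of $m$, and that
\[
\int q+\kappa^{-2}h^2\,d\bmu\le D,\qquad e^{-L^2}\le D\le\kappa .
\]
Then $\sigma(\phi)\le L^{-5/4}D$ for every $1$-Lipschitz function $0\le\phi\le1$ supported in $B_1$.
\end{thm}

We use coordinates on $\Sigma$ in which area is Lebesgue measure. Then $\dv_\Sigma$ is the Euclidean divergence, and the metric is Euclidean up to $O(\kappa)$. Take $z_i$ and $Y_0$ from Lemma \ref{lip} on $B_5$, and extend the $z_i$ to $\R^n$ with $\int|\nabla z_i|^2\le CD$. On $B_5$ put
\[
\fm=Q+|e|+(\pi_\#\mu+dx)\res Y_0^c+\Big(\sum|\nabla z_i|^2+D\Big)dx .
\]
Then $\fm(B_5)\le CD$.

A subscript $u$ denotes convolution with the heat kernel $G_u=(4\pi u)^{-n/2}e^{-|x|^2/4u}$. We only use $u\in[\kappa^{3\alpha_1},\kappa^{\alpha_1}]$, where $\alpha_1=\alpha_1(n)$ is very small, and we only evaluate in $B_3$. An error is \emph{negligible} if it is at most $\kappa^cD$, or at most $\kappa^c\sqrt D$ for quantities linear in $z_i$. Here $c$ is independent of $\alpha_1$, so fixed powers of $1/u$ do not matter. The part of $G_u$ beyond distance $L^2\sqrt u$ is always negligible. We omit negligible errors.

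On the $i$-th graph, $p$ agrees with $\nabla z_i$ up to an error which is negligible in $L^1$. So Jensen's inequality gives
\begin{equation}\label{jensen}
A_u\ge\sum_i\nabla z_{i,u}\otimes\nabla z_{i,u}.
\end{equation}
By \eqref{hor} and $\nabla^2G_u\ge-G_u/2u$, we have $\Delta e_u\ge-Q_u/2u$. That is,
\begin{equation}\label{mono}
\p_u(ue_u)\ge\tfrac12\sigma_u .
\end{equation}

\begin{lem}\label{flux}
Let $V_k$ be the sum of the $k$ largest $z_i$, and let $V=\sum_{k=1}^mV_k$. For a suitable $c>0$, the function $\Phi_u=\Delta V_u+\kappa^c\sqrt D$ satisfies $|\Delta z_{i,u}|\le\Phi_u$ for all $i$.
\end{lem}

\begin{proof}
Since $z_i$ is a difference of consecutive $V_k$, it suffices to show that $\Delta V_{k,u}\ge0$ up to a negligible error. Let $\psi$ be a mollifier of radius $\varrho=\kappa^{c_1}$, with $c_1$ small. Let $g$ be a smooth convex function with $g(s)=s_+$ for $|s|\ge D$. Put
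\[
G(x,b)=\int\psi(x-\pi)\,g(z-b)\,d\bmu+\tfrac12Db^2,\qquad\tilde V(x)=\min_b\big(G(x,b)+kb\big).
\]
The minimizer satisfies $|b|\le\varrho^{-C}$, since $|e|*\psi\le\varrho^{-C}D$. We have $V_k=\min_b(\sum(z_i-b)_++kb)$. Hence Poincar\'e's inequality gives $\|\tilde V-V_k\|_{L^1}\le C\varrho\sqrt D+\varrho^{-C}D$.

Let $S=\int\psi g''q\,d\bmu$. Apply \eqref{vert} to $\psi g'$, and the horizontal identity to $g\nabla\psi$ and to $\psi g'\p_i$. We obtain
\[
S\le\varrho^{-C}\sqrt D,\qquad\Delta_xG=S+O(\kappa^{1/2}\varrho^{-C}\sqrt D),
\]
\[
|\nabla_xG_b|\le(1+C\kappa)\sqrt{S(G_{bb}-D)}+\varrho^{-C}D .
\]
By Cauchy--Schwarz, $|\nabla_xG_b|^2/G_{bb}\le(1+C\kappa)S+\varrho^{-C}D$. Therefore
\[
\Delta\tilde V=\Delta_xG-|\nabla_xG_b|^2/G_{bb}\ge-\kappa^{1/2}\varrho^{-C}\sqrt D .
\]
Now convolve with $G_u$.
\end{proof}

By Plancherel's theorem,
\begin{equation}\label{lp}
\iint\Phi_u^2\,dx\,du\le CD .
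\end{equation}

Let $\CK$ be the convex set of symmetric matrices $B$ with $0\le B\le\mathrm{Id}$ and $\tr B\le2$. The next lemma is proved at the end of this section.

\begin{lem}\label{field}
Let $\eta>0$ be small. Consider finitely many balls $B_{r_j}(x_j)\subset\R^n$ with
\[
r_j\ge e^{-1/\eta},\qquad\sum_jr_j^{n-3/2}\le\exp(-C\log^2\eta).
\]
Then there is a smooth vector field $X$ with $|X|\le\eta$ and $\dist(\nabla X,\CK)\le\eta$. On each of the balls, $\dv X\ge2-\eta$ and $\nabla X$ oscillates by at most $\eta$.
\end{lem}

For $s<u$, put $\lambda_i^\pm(s,u)=G_{u-s}*(\Delta z_{i,s})^\pm$. Then $\lambda_i^++\lambda_i^-\le\Phi_u$. We first show that $\sigma$ can only be positive because of the interaction of $\lambda_i^+$ with $\lambda_i^-$.

\begin{lem}\label{window}
Let $\ell=\log^3L$ and $s=e^{-\ell}R^2$, where $s$ and $R^2$ lie in the above range. If $0\le\phi\le1$ is supported in $B_2$ and $|\nabla\phi|\le1/R$, then
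\[
\sigma(\phi)\le C\sum_i\int_{2s}^{R^2}\!\!\int\phi\,\lambda_i^+(s,u)\,\lambda_i^-(s,u)\,dx\,du+L^{-10}D .
\]
\end{lem}

\begin{proof}
Put $\eta=L^{-20}$. By a partition of unity we may assume that $\phi$ is supported in a ball of radius $R$, which we rescale to $B_1$. It suffices to obtain the error $C\eta D'$, where $D'=\fm(B_4)$ after rescaling. Put
\[
r=\sqrt s,\qquad\zeta_i=z_{i,2s},\qquad\varsigma=\eta^3\sqrt{D'},\qquad A^\zeta=\sum\nabla\zeta_i\otimes\nabla\zeta_i,\qquad e^\zeta=\tfrac12\tr A^\zeta .
\]

1) Call a ball $B_\varrho(x)$ with $x\in B_2$ and $\varsigma\le\varrho\le r/\eta$ \emph{heavy} if $\fm(B_\varrho(x))\ge\eta\varsigma^2\varrho^{n-2}$. Let $W$ be the set of centers of heavy balls. We claim that
\begin{equation}\label{offW}
\big(|A-A^\zeta|+|e-e^\zeta|\big)(B_1\setminus W)\le C\eta D' .
\end{equation}

Let $\vartheta$ be a smoothed truncation of the identity at the levels $\pm C\varsigma$, and let $\chi$ be a cut-off. Apply \eqref{vert} to $\chi\vartheta(z-\zeta_i)$. Apply the horizontal identity to $\chi\vartheta(z-\zeta_i)\nabla\zeta_i$, and subtract. This is the truncation argument of \cite{BG}, and it gives
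\[
\int\chi\vartheta'\big(q-2\nu_z\,p\cdot\nabla\zeta_i+|\nabla\zeta_i|^2\big)\,d\bmu\le C\varsigma\Big(\sqrt{D'}+\int\chi|\Delta\zeta_i|\,dx\Big).
\]
By Lemma \ref{flux} and an integration by parts, the last integral is at most $C\sqrt{D'}$. Hence
\begin{equation}\label{bg}
\int_{\{|z-\zeta_i|\le C\varsigma\}}|p-\nabla\zeta_i|^2\,d\bmu\le C\eta^3D' .
\end{equation}

Let $x\notin W$. Sum Poincar\'e's inequality over the dyadic radii between $\varsigma$ and $r/\eta$, of which there are at most $CL^2$. This shows that $|z_i-\zeta_i|\le C\varsigma$ on $B_{20\varsigma}(x)$. The mass above that ball which is not on the graphs is at most $C\eta\varsigma^n$.

Consider a point above $B_{10\varsigma}(x)$ which is farther than $C\varsigma$ from all the $\zeta_i$. Its ambient $\varsigma$-ball has mass at most $C\eta\varsigma^n$. By the monotonicity formula \cite[\S17]{Si}, almost every such point is the center of a ball $B$ with $\mu(B)\le C\varsigma^2\int_Bh^2$. By Besicovitch's theorem these points have negligible total mass. So \eqref{bg} applies to all the remaining mass above $B_{10\varsigma}(x)$.

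The integral of $|\nabla\zeta_i|^2$ over $Y_0^c$, against $\pi_\#\mu+dx$, is negligible, and so is $|\nabla\zeta_i|^4$. Cauchy--Schwarz now gives \eqref{offW} for $A$. Since $|e|(B_{10\varsigma}(x))\le C\eta\varsigma^n$, Lemma \ref{lip} applies on $B_\varsigma(x)$. Summing over a cover and using \eqref{bg}, we get $|\sigma|(B_1\setminus W)\le C\eta^3D'$. This proves \eqref{offW}.

2) Choose disjoint heavy balls $B_{\varrho_j}(x_j)$ by Vitali's lemma. Then $\sum\varrho_j^{n-2}\le\eta^{-7}$. Call $j$ \emph{large} if $\varrho_j\ge\eta r$, and put $r_1=r/\eta^2$. Take the balls $B_{3r_1}(x_j)$ for large $j$, and $B_{5\varrho_j}(x_j)$ for the others. The sum of their radii to the power $n-\frac32$ is at most $\eta^{-C}\sqrt r$. So Lemma \ref{field} applies with $\eta^2$ in place of $\eta$, and gives a field $X$. Put
\[
\delta(e,A)=(2-\dv X)\,e-A:(\mathrm{Id}-\nabla X).
\]
By \eqref{hor} with $Y=\phi X$, we have $\sigma(\phi)\le\int\phi\,\delta(e,A)+C\eta D'$.

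We replace $(e,A)$ by $(e^\zeta,A^\zeta)$. Let $\chi$ equal $1$ on the large balls $B_{r_1}(x_j)$ and vanish outside the balls $B_{2r_1}(x_j)$, with $|\nabla\chi|\le C/r_1$. The matrix $\phi\chi(\mathrm{Id}-\nabla X)$ is nonnegative up to $C\eta$. It changes by at most $C\eta$ under convolution with $G_{2s}$. Since also $|\dv X-2|\le C\eta$ on $\spt\chi$, \eqref{jensen} gives
\[
\int\phi\chi\,\delta(e,A)\le\int\phi\chi\,\delta(e^\zeta,A^\zeta)+C\eta D' .
\]
With the weight $1-\chi$, we use \eqref{offW} outside $W$. The set $W\cap\{\chi<1\}$ is covered by the small balls, on which $\delta(e,A)\le C\eta\fm$. These balls have total volume at most $C(\eta r)^2\eta^{-7}$. No point of $\{\chi<1\}$ is the center of a heavy ball of radius at least $r$, so $|\nabla\zeta_i|^2\le C\eta^7D'/r^2$ there. Hence $\delta(e^\zeta,A^\zeta)$ has mass at most $C\eta^2D'$ on $W\cap\{\chi<1\}$. Altogether,
\begin{equation}\label{stress}
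\sigma(\phi)\le\int\phi\,\delta(e^\zeta,A^\zeta)+C\eta D'\le-\sum_i\int\Delta\zeta_i\,\nabla\zeta_i\cdot\phi X\,dx+C\eta D' .
\end{equation}
In the last step we integrated by parts, using
\[
\dv\big(\tfrac12|\nabla\zeta|^2\mathrm{Id}-\nabla\zeta\otimes\nabla\zeta\big)=-\Delta\zeta\,\nabla\zeta .
\]

3) Drop the index $i$, and put $\lambda=\Delta\zeta$ and $S=\eta^2$. Write $\nabla\zeta=\nabla\zeta_S-\int_0^S\nabla G_v*\lambda\,dv$. The first term contributes at most
\[
\sup|X|\int\Phi_{S/2}\,|\nabla z|_{S/2}\le C\eta^2S^{-1/2}D'=C\eta D' .
\]
After symmetrizing, the second term contributes
\[
-\int_0^S\!\!\iint\frac{(x-y)\cdot\big(\phi X(x)-\phi X(y)\big)}{4v}\,G_v(x-y)\,\lambda(x)\lambda(y)\,dx\,dy\,dv
\]
to the right side of \eqref{stress}. Up to $C\eta|x-y|^2$, the numerator lies between $0$ and $\phi(x)|x-y|^2$. So pairs of equal sign help. Write $\lambda=\lambda^+(s,2s)-\lambda^-(s,2s)$, and use $|x|^2G_v/v\le CG_{2v}$ and the semigroup property. The pairs of opposite sign give the integral in the lemma. The remaining errors, including those from the variation of $\phi$, are at most $C\eta\iint\Phi_u^2$. This is at most $C\eta D'$ by the local form of \eqref{lp}.
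\end{proof}

\begin{proof}[Proof of Theorem \ref{signed}]
1) Put $\Lambda=L^{0.9}$ and $\Pi(u)=\int\phi\,(\sigma_u)^+dx$. Then $\Pi(u)\le CD$ and $\sigma(\phi)\le\Pi(u)+C\sqrt uD$. Consider the scales $\kappa^{\alpha_1}e^{-i\Lambda}$ with $0\le i\le\alpha_1L/\Lambda$. If $\Pi$ grows by a factor $1+L^{-0.05}$ at each step, then its first value is at most $CD\exp(-cL^{0.05})$, and we are done. Otherwise there are consecutive scales $a_0$ and $a_2=e^{-\Lambda}a_0$ with $\Pi(a_2)\le(1+L^{-0.05})\Pi(a_0)$.

Let $\tilde\phi=(\phi\,1_{\{\sigma_{a_0}>0\}})_{a_0}$, cut off to $B_2$. Then $|\nabla\tilde\phi|\le Ca_0^{-1/2}$. Up to errors smaller than $L^{-10}D$, which we omit from now on,
\begin{equation}\label{neg}
\sigma(\tilde\phi)=\Pi(a_0),\qquad\int\tilde\phi\,(\sigma_{a_2})^-\le\Pi(a_2)-\Pi(a_0)\le L^{-0.05}\Pi(a_0).
\end{equation}
By \eqref{lp} there is $a_1\in[e^{-\Lambda/2}a_0,e^{-\Lambda/4}a_0]$ with $a_1\int\Phi_{a_1}^2\le CD/\Lambda$. Put
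\[
b(x)^2=a_1^{1-n/2}\int e^{-|x-y|/\sqrt{a_1}}\,d\fm(y).
\]
Then $|\nabla\log b|\le a_1^{-1/2}$ and $\int b^2\le Ca_1D$. Hence $\int b\,\Phi_u\le C\int b\,\Phi_{a_1}\le CD\Lambda^{-1/2}$ for $u\le a_1$.

2) We show that the region where $u\Phi_u$ is much larger than $b$ is controlled by $\sigma^-$. Let $O$ be the set of $x$ for which $\sigma_u(x)<-(Q_u(x)+D)/\Lambda$ for some $u\in[2a_2,a_1]$. Each $x\in O$ is the center of a ball $B$ of radius at most $L^2\sqrt{a_1}$ with $Q(B)\le C\Lambda\int_B(\sigma_{a_2})^-$. By Besicovitch's theorem,
\[
\int_O\tilde\phi\,dQ\le C\Lambda\int\tilde\phi\,(\sigma_{a_2})^- .
\]
For $x\notin O$ we have $Q_u\le4(e_u+D)$, and \eqref{mono} gives $\p_u(u(e_u+D))\ge-C(e_u+D)/\Lambda$. Integrating from $u$ to $a_1$, we get $uQ_u(x)\le Cb(x)^2$. It follows that $u(Q\res O^c)_{2u}\le Cb^2$ everywhere.

Let $\xi=1_{Y_0}\nabla V$. Then $|\xi|^2dx\le CQ$ and $\Phi_u=\dv\xi_u$. By the previous bound, $u|\dv(1_{O^c}\xi)_u|\le Cb$. So for a large constant $C_1$, we have $\Phi_u\le2|\dv(1_O\xi)_u|$ on $\{u\Phi_u>C_1b\}$. The weight $\tilde\phi$ is almost constant at these scales, so Plancherel's theorem yields
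\begin{equation}\label{exc}
\int_{2a_2}^{a_1}\!\!\int_{\{u\Phi_u>C_1b\}}\tilde\phi\,\Phi_u^2\,dx\,du\le C\int_O\tilde\phi\,dQ\le C\Lambda\int\tilde\phi\,(\sigma_{a_2})^- .
\end{equation}

3) Put $s_j=e^{-j\ell}a_1$. Apply Lemma \ref{window} to $\tilde\phi$ with $R^2=s_{j-1}$, for $1\le j\le\Lambda/3\ell$, and sum over $j$. On $\{u\Phi_u>C_1b\}$ we use \eqref{exc}. Elsewhere,
\[
\lambda_i^+\lambda_i^-\le\Phi_u\min(\lambda_i^+,\lambda_i^-)\le\frac{C_1b}{2u}\big(G_{u-s_j}*|\Delta z_{i,s_j}|-|\Delta z_{i,u}|\big).
\]
The integral of $b$ times the bracket is at most
\[
\int b\big(|\Delta z_{i,s_j}|-|\Delta z_{i,s_{j-1}}|\big)+C\sqrt{s_{j-1}/a_1}\int b\,\Phi_{a_1}.
\]
The first terms telescope, and the second ones are summable. Thus
\[
\frac\Lambda\ell\,\Pi(a_0)\le C\ell D\Lambda^{-1/2}+C\Lambda\int\tilde\phi\,(\sigma_{a_2})^- .
\]
By \eqref{neg} the last term can be absorbed. So $\Pi(a_0)\le C\ell^2L^{-1.35}D$, which proves the theorem.
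\end{proof}

\begin{cor}\label{slice}
Let the flow be $\eps$-close, with multiplicity $m$, to a reference which need not be exact. Let $\kappa=\eps^\alpha=e^{-L}$. For $\phi\ge0$, let $\phi^*(y)$ be the supremum of $\phi+\kappa^2|\nabla\phi|$ on $B_{C\kappa^2}(y)$. Then for almost every $t$,
\[
|e|(\phi)\le C\int\phi^*(q+\kappa^2h^2)\,d\bmu,\qquad\sigma(\phi)\le C\int\phi^*\big(L^{-5/4}q+\kappa^2h^2+e^{-L^2}\big)\,d\bmu .
\]
\end{cor}

\begin{proof}
Use a partition of unity at scale $\kappa^2$. The first bound follows from Lemma \ref{lip}. For the second, let $D$ be the scale invariant integral of $q+\kappa^2h^2$ over one of the balls, plus $e^{-L^2}$. If $D\le\kappa$, rescale and apply Theorem \ref{signed}. Otherwise apply \eqref{vert} to $z\chi^2$. This bounds the integral of $q$ by $\kappa/2$ plus that of $C\kappa^2h^2$. Hence $D$ is bounded by the integral of $C\kappa^2h^2$, and $|\sigma|\le CD$ suffices.
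\end{proof}

We finish the section by constructing the vector field.

\begin{proof}[Proof of Lemma \ref{field}]
1) Let $F\subset B_1\subset\R^{n-1}$ be compact with small measure $\delta$. We construct a field $Z$ on $B_2$ such that $\nabla Z$ is symmetric and
\[
0\le\nabla Z\le\mathrm{Id},\qquad|Z|\le C\delta^{1/(n-1)},\qquad\dv Z\ge\tfrac12\ \text{ on }F .
\]
Choose a smooth $0<G\le1$ with $G=1$ on $F$ and $\int G\le2\delta$. Consider the problem
\[
\det\nabla^2g=G(y+\nabla g)\ \text{ in }B_3,\qquad g=0\ \text{ on }\p B_3 .
\]
It has the convex subsolution $(|y|^2-9)/2$, and hence a smooth convex solution \cite[Theorem 7.1]{CNS}. The map $x=y+\nabla g(y)$ is expanding, so $\int\det\nabla^2g\le\int G$. By Alexandrov's estimate and convexity, $|\nabla g|\le C\delta^{1/(n-1)}$ on $B_{5/2}$.

Put $Z(x)=\nabla g(y)$. Then $\nabla Z=\nabla^2g\,(\mathrm{Id}+\nabla^2g)^{-1}$. For $x\in F$, the matrix $\nabla^2g$ has determinant one, and so has an eigenvalue at least $1$.

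2) Put $b=\eta^{32n}$ and $\varpi=\sum r_j^{n-3/2}\delta_{x_j}$. Call $x$ \emph{$i$-concentrated} if
\[
\varpi(B_{b^{i+1}}(x))\ge b^{n-5/4}\varpi(B_{b^i}(x))>0 .
\]
Define $i_j$ by $b^{i_j+1}<r_j\le b^{i_j}$, so that $i_j\le1/\eta$. Suppose that $x_j$ is $i$-concentrated for exactly $k$ indices $i<i_j$. Then $r_j^{n-3/2}\le\varpi(\R^n)\,b^{(n-5/4)(i_j-k)}$, so $b^{n(k+1)}\le\varpi(\R^n)$. By hypothesis, $k$ is therefore at least a large multiple of $|\log\eta|$.

The $i$-concentrated points in any ball of radius $b^i/4$ are covered by $b^{5/4-n}$ balls of radius $2b^{i+1}$. Enlarge these by the factor $\eta^{-4}$ and project them to a hyperplane. The image has measure at most $Cb^{1/8}b^{i(n-1)}$.

3) Put $X_0=0$. Given $X_i$ with $|\nabla^2X_i|\le C\eta^4b^{-i}$, take a partition of unity $\chi_a$ subordinate to balls $B_{b^i/4}(c_a)$. Let $B_a$ be the point of $\CK$ nearest to $\nabla X_i(c_a)$, and put $g_a=2-\tr B_a$. Let $v_a$ be a top eigenvector of $B_a$. On $v_a^\perp$ we have $B_a\le1-g_a/2$.

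Apply 1) in $v_a^\perp$ to the projected set from 2). Mollify at scale $b^{i+1}\eta^{-4}/2$, divide by $n$, and extend constantly along $v_a$. This gives a field $Z_a$ with
\[
\nabla Z_a\ge0,\qquad\dv Z_a\le1,\qquad|Z_a|\le C\eta^4b^i,\qquad|\nabla^2Z_a|\le C\eta^4b^{-i-1}.
\]
Moreover, $\dv Z_a\ge1/2n$ at the $i$-concentrated points of $\spt\chi_a$. Note that $B_a+\frac12g_a\nabla Z_a\in\CK$. Put $X_{i+1}=X_i+\frac12\sum_a\chi_ag_aZ_a$.

As $\CK$ is convex, each step increases $\dist(\nabla X_i,\CK)$ by at most $C\eta^4$. Up to the same error, each increment of $\nabla X_i$ is nonnegative. At an $i$-concentrated point, the gap $2-\dv X_i$ is multiplied by at most $1-1/4n$, up to $C\eta^3$.

Let $X$ be the field after $\max i_j$ steps. By 2), the gap at $x_j$ is at most $\eta^2$ after $i_j$ steps. At that stage $\nabla X_{i_j}$ oscillates by at most $C\eta^4$ on $B_{r_j}(x_j)$. The later increments are nonnegative up to $C\eta^3$, and on this ball they have total trace at most $C\eta^2$. So their sum is at most $C\eta^2$ there.
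\end{proof}

\section{The argument}\label{arg}

Let $x\in M_0$. Consider orthonormal coordinates centered at $x$, and graphical mean curvature flows on $P_r$ with slope at most $1/10$. Let $\omega(x,r)$ be the infimum of the $\eps$ for which the flow in $B_r\times(-r,r)$ is $\eps$-close to such a graph. We put $\omega=r$ if this infimum exceeds $r$. Then $\omega$ is nondecreasing in $r$. We call $x$ \emph{flat} if $\Theta(x,0)$ is an integer and $\omega(x,r)=O(r^k)$ for every $k$.

Theorem \ref{main} is a consequence of the next two propositions.

\begin{prop}\label{small}
The points of $M_0$ which are not flat form a set of dimension at most $n-1$.
\end{prop}

\begin{prop}\label{open}
Every flat point $x$ is regular, with multiplicity $\Theta(x,0)$, and has the second property stated in Theorem \ref{main}.
\end{prop}

The first proposition rests on the following covering statement.

\begin{lem}\label{cover}
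Given $m$, $k$ and $s>n-1$, there is $R_0$ with the following property. Let $r$ be small and $\Theta(x,0)=m$. Suppose that the density ratios at $(x,0)$ are at most $m+1/R_0$ up to scale $R_0r$, and that
\begin{equation}\label{doub}
0<\omega(x,Rr)\le R^k\omega(x,r)\qquad\text{for dyadic }1\le R\le R_0 .
\end{equation}
Then $\{\Theta(\cdot,0)\ge m\}\cap\bar B_{2r}(x)$ is covered by finitely many balls with dyadic radii $r_i\le r/2$ and $\sum r_i^s\le r^s$.
\end{lem}

\begin{proof}
Suppose not. Take counterexamples with $R_0\to\infty$, rescaled to $x=0$ and $r=1$. The sets in question subconverge to a compact set $K_\infty$, and $\CH^s(K_\infty)>0$. The flows subconverge to a self-similar flow of density $m$. Its spatial spine is a linear space containing $K_\infty$ \cite{Wh}. So for $t<0$ the limit is a hyperplane $\R^n$ with multiplicity $m$. In particular $\eps_j=\omega_j(0,1)\to0$.

1) \emph{The reference.} By \eqref{doub}, on each $P_R$ the $j$-th flow is $CR^k\eps_j$-close to an exact reference, which converges smoothly to $\R^n$. By Lemma \ref{fit}(iii), $Z/\eps_j$ subconverges to a bounded caloric function $m\bar u$. Add $\eps_j\bar u$ to the reference and use (S). On $P_{R/2}$ we may then assume that $Z/\eps_j\to0$.

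By Lemma \ref{fit}(ii), the references obtained for two values of $R$ now differ by $o(\eps_j)$. A diagonal argument gives exact references $\Sigma^j$ on exhausting cylinders. On each $P_R$ they satisfy $K\to0$, $|z|\le CR^k\eps_j$ and $Z/\eps_j\to0$.

For a quadratic form in $(h,p,z)$, we use brackets $\lan\cdot\ran$ to denote the limit of $\eps_j^{-2}\pi_\#(\,\cdot\;\bmu_t)\,dt$. By Lemma \ref{fit}(i) these limits exist on $\{t<0\}$ along a subsequence, and they grow polynomially. By \eqref{fv},
\begin{equation}\label{limid}
\dv\lan zp\ran=\lan|p|^2+zh\ran,\qquad\nabla\lan z^2\ran=2\lan zp\ran .
\end{equation}
By \eqref{mv} and the definition of $\eps_j$, the measure $\lan z^2\ran$ does not vanish on $P_2$.

2) \emph{The density inequality.} Let $x\in K_\infty$ be the limit of points $x_j$ with $\Theta(x_j,0)\ge m$. Translate $\Sigma^j$ vertically so that $\Sigma_0^j$ passes through $x_j$. In the limit this replaces $z$ by $z-b$ for a constant $b$, and leaves $h$ and $p$ unchanged.

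We use Lemma \ref{weiss} centered at $x_j$, with $\beta=\frac12$ and a fixed cut-off between $B_R$ and $B_{2R}$. For all $-8\le t<0$,
\[
\int_{2t}^t\Big(\int_{B_{2R}}(q+h^2)\,d\bmu+|e|(B_{2R})\Big)\le CR^C\eps_j^2|t|^{-C}.
\]
This follows from Lemma \ref{fit}(i) if $|t|\ge\eps_j^{\alpha/4}$, and from the area and energy bounds otherwise.

Split $\CR$ at $\Xi=C|t|^{-c}$, with $c$ small. The inner part of the first integral is at most $o(1)e^{-\tau/4}(D+P+I)$. The outer part and the second integral are controlled by the last display, by Gaussian decay and by the choice of $j_0$. Together with \eqref{w2}, we obtain
\[
F'\le-P+o(1)e^{-\tau/4}(P+I)+\mathsf r,\qquad I'\le\tfrac1{16}I+CP+\mathsf r,\qquad\int\mathsf r\,d\tau\le\big(o(1)+CR^Ce^{-cR^2}\big)\eps_j^2 .
\]
Here $o(1)$ refers to $j\to\infty$ with $R$ fixed. As $\tau\to\infty$, $F$ tends to $\Theta(x_j,0)-m\ge0$. At a suitable time in $(-8,-4)$ we have $|F|+I\le CR^C\eps_j^2$. Integrating the two inequalities from that time gives $\int P+\sup e^{-\tau/8}I\le CR^C\eps_j^2$. Integrating the first one again, from $\tau$ to $\infty$, gives
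\begin{equation}\label{Fpos}
F\ge-\big(o(1)+CR^Ce^{-cR^2}\big)\eps_j^2\qquad\text{for }-4\le t<0 .
\end{equation}

3) \emph{The frequency.} Now let $\beta$ be any real constant. Divide by $\eps_j^2$, and let first $j\to\infty$ and then $R\to\infty$. Denote the limits of $I$, $D$, $P$ and $e(\chi\rho)$ by $I$, $D$, $P_\beta$ and $E$. Then $F\to E-\beta I/2$. By \eqref{w2} and Cauchy--Schwarz,
\[
P_\beta=P_0-2\beta D+\beta^2I,\qquad(D-\beta I)^2\le IP_\beta .
\]
Hence \eqref{w1} becomes $(E-\frac12\beta I)'\le-P_0+\frac12D+\beta(D-\frac12I)$. As $\beta$ is arbitrary,
\[
I'=I-2D,\qquad E'\le-P_0+\tfrac12D .
\]
By \eqref{Fpos} and Corollary \ref{slice}, we have $\frac12I\le2E\le D$. In particular $I$ is nonincreasing. Since the limit of $Z/\eps_j$ vanishes, we have $I\ge mb^2/|t|$. So $b=0$, and $I$, $D$, $P_\beta$ are Gaussian integrals of the measures from 1). For example, with $\rho_x$ the Euclidean kernel centered at $x$,
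\[
P_\beta=P_{x,\beta}=|t|^{-1}\int\rho_x\Big\lan\big(|t|h-\tfrac12p\cdot(y-x)+\beta z\big)^2\Big\ran .
\]

At some time in $(-4,0)$ we have $I>0$. From then on, $N=2E/I\ge\frac12$ satisfies
\[
N'\le-\frac{2P_N+(2N-1)(D-NI)}I\le-\frac{2P_N}I,\qquad\big|(\log I)'+2N-1\big|\le2\sqrt{P_N/I}.
\]
So $N$ decreases to a limit $\beta_x\ge\frac12$, and $\int P_N/I<\infty$. Hence $I$ stays positive, with bounded ratios on unit intervals. As $\tau\to\infty$,
\begin{equation}\label{pinch}
\int_\tau^{\tau+1}P_{x,\beta_x}=o(1)\int_\tau^{\tau+1}I_x,\qquad\int_\tau^{\tau+1}D_x=(\beta_x+o(1))\int_\tau^{\tau+1}I_x .
\end{equation}

4) \emph{The contradiction.} Choose a subset of $K_\infty$ of positive $\CH^s$ measure on which $\beta_x\le B$, for some $B$. Given $\delta>0$, choose a further such subset on which $|\beta_x-\beta|\le\delta$ for one $\beta$, and on which the terms $o(1)$ in \eqref{pinch} are at most $\delta$ for all $\tau\ge\tau_1$.

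This subset has $s$-dimensional content at least $cr^s$ in arbitrarily small balls of radius $r$ \cite[3.6]{Si}. As $s>n-1$, such a ball contains points $x_0,\dots,x_n$ of the subset which span a simplex of volume at least $cr^n$. Rescale to $r=1$ and restrict to $0\le\tau\le1$. Label the points so that $\int I_{x_0}$ is largest, and normalize this integral to be $1$.

Test the second identity in \eqref{limid} with $(y-x_0)\rho_{x_0}$. This gives
\[
\iint|y-x_0|^2\rho_{x_0}\lan z^2\ran\le C\int(I_{x_0}+D_{x_0})\le C(B).
\]
So $\lan z^2\ran$ has mass at least $c(B)$ in a ball $B_M$, with $M=M(B)$. On the other hand, subtract the linear forms in $P_{x_i,\beta}$ from one another. By \eqref{pinch}, both $\lan|p|^2\ran$ and $\lan(|t|h+\beta z)^2\ran$ have mass at most $C(B)\delta$ in $B_{2M}$. Test the first identity in \eqref{limid} with a cut-off. It follows that $\beta\lan z^2\ran$ has mass at most $C(B)\sqrt\delta$ in $B_M$. Since $\beta\ge\frac12-\delta$, this is impossible for small $\delta$.
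\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
By White's stratification theorem \cite{Wh}, every point of $M_0$ outside a set of dimension at most $n-1$ has a planar tangent flow, and hence integer density. So it suffices to consider a bounded set $F$ of points $x$ with $\Theta(x,0)=m$ and $\omega(x,r)\ge r^k$ along some sequence $r\to0$.

Fix $s>n-1$ and a large $k'$. Apply the maximal inequality to the increments of $\log\omega(x,2^{-i})$. For infinitely many $I$, it shows that the hypotheses of Lemma \ref{cover}, with $k'$ in place of $k$, fail at $x$ for at most $CkI/k'$ of the radii $2^{-i}$ with $i\le I$.

We build a tree of balls with dyadic radii, starting from a finite cover of $F$. Call a ball of radius $r$ \emph{good} if it contains a point at which those hypotheses hold at scale $r$. Its children are then the balls given by the lemma. The children of any other ball are at most $C$ balls of radius $r/2$ which cover it. Give a ball of radius $r$ with $l$ bad ancestors the weight $r^sC^{-l}$. The total weight of the children of a ball is at most its own weight.

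Each $x\in F$ lies in all balls of some branch. Let $\delta>0$, and take $k'$ large. By the count above, this branch contains arbitrarily small balls of weight at least $r^{s+\delta}$. Taking the first such ball below a given size on each branch, we get $\CH^{s+\delta}(F)<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Let the origin be flat, with density $m$. By Lemma \ref{fit}(ii), the approximating solutions at scales $r$ and $r/2$ differ by $O(r^k)$, for every $k$ and with all derivatives. So they can be written as graphs over one plane, with uniformly bounded derivatives. By induction on the scale, no other part of the flow lies above $P_r$.

Fix a small $K_0$ and then a large $N_0$. After a dilation, the density ratios at the origin are very close to $m$, and the following statements hold for $N=N_0$ with $R_N=1$.
\begin{itemize}
\item[(A$_N$)] For $-1/N\le t\le0$ the flow is $\exp(-N^{0.9})$-close to an exact reference $\Sigma^N$ with $K\le2K_0$. It is defined on $\{d<R_N\}$, where $R_N\ge\frac12$ and $d$ is the distance in $\Sigma_0^N$ from the point above the origin.
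\item[(B$_N$)] For $r\le1/N$ the flow is $r^{N^{0.9}}$-close on $P_r$ to an exact reference.
\end{itemize}
We show that they imply (A$_{10N}$) and (B$_{10N}$), with $R_{10N}=R_N-6\delta$ and $\delta=N^{-0.02}$. The losses in the radius and in $K$ will be summable. Put
\[
t_*=-\frac1{5N},\qquad s=\log\frac{t_*}t,\qquad R=R_N-2\delta,\qquad\varrho=Re^{-(s-10)_+/4},\qquad\eps=e^{-N^{0.89}(1+s_+)} .
\]
We work in the region $\mathcal U=\{d\le(1+\delta)\varrho,\ |t|\le1/(1.1N)\}$. Near each of its points, (A$_N$) or (B$_N$) gives an $\eps$-close exact reference, and the flow has multiplicity $m$. Any fixed power of $1/|t|$ is smaller than any fixed power of $1/\eps$.

1) \emph{The center.} Glue the references in (A$_N$) and (B$_N$) by a dyadic partition of unity about the origin. By Lemma \ref{fit}(ii), the result is the graph of a function $u^\circ$ with $K\le3K_0$. From now on $d$ refers to this graph, which changes it by a factor $1+O(e^{-N^{0.89}})$.

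For $X=(x,t)\in\mathcal U$, let $P(X)$ be the parabolic cylinder of radius $t^2$ centered at $X$. Let $\omega(X)\le\eps$ be the least error with which the flow is close on $P(X)$ to a graphical solution of slope at most $1$. Let $u_X$ be the corresponding fit from Lemma \ref{fit}(iv). Take a partition of unity $\chi_X$ on $\mathcal U$ subordinate to cylinders $\frac14P(X)$, and put
\[
u=u^\circ+\sum_X\chi_X(u_X-u^\circ).
\]
The sum is $O(\eps^{1/2})$ in $C^{k_0}$, so the graph $\Sigma$ of $u$ is a reference with $K\le4K_0$. Let $\omega^*(X)$ be the supremum of $\omega$ on $5P(X)$. By Lemma \ref{fit}(iv), in $\mathcal U$ we have
\begin{equation}\label{center}
|z|\le C\omega^*,\qquad|f|\le|t|^{-C}(\omega^*)^{3/2}.
\end{equation}
Conversely, apply (S) on $4P(X)$ and then \eqref{mv}. This gives
\begin{equation}\label{conv}
\omega(X)^2\le|t|^{-C}\Big(\iint_{4P(X)}z^2+\sup_{4P(X)}f^2\Big).
\end{equation}

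2) \emph{The weight.} Let $L=\alpha\log(1/C\eps)$ and $\lambda_*=R^2/4|t_*|$. Define $\beta$ and $\lambda$ by
\[
\beta'=C_1\big(K_0Ne^{-s/4}+N^2L^{-5/4}\big),\qquad\lambda'=2\beta,
\]
with $2\beta=\lambda_*$ and $\lambda=\lambda_*-N^{0.9}$ at $t_*$. Here $C_1$ is a large constant. We have $\int N^2L^{-5/4}d\tau\le CN^{0.89}$. So for small $K_0$ and large $N_0$, both $\beta'$ and $\int\beta'$ are at most $N/100$, and $N/10\le\beta\le N$.

Up to the shift by $N^{0.9}$, the function $\lambda$ is tangent to $R^2e^\tau/4$ at $t_*$, and it is less convex. For $s\ge10$ it grows linearly, whereas $\varrho^2/4|t|$ grows exponentially. Therefore
\begin{equation}\label{floor}
\lambda\le\frac{\varrho^2}{4|t|}-cN^{0.9}(1+s_+),\qquad\text{and}\qquad\lambda\le0\ \text{ for }|t|\ge\frac1{1.5N}.
\end{equation}

3) \emph{The Carleman estimate.} Use Lemma \ref{weiss} for $\Sigma$, with a cut-off $\chi$ between $d=\varrho$ and $d=(1+\delta/2)\varrho$. Start at $|t|=1/(1.2N)$. By \eqref{floor} and the area and energy bounds, all terms supported near the transition region have integral at most $1$ against $e^{\lambda-\tau}d\tau$. The same holds for the term $e^{-L^2}$ in Corollary \ref{slice}. We omit these terms.

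By Corollary \ref{slice}, and since $\Xi^C|z|\le\eps^{1/2}$,
\[
\CR\le CK_0e^{-s/4}(D+P+I)+\tfrac18P+C|t|\int\chi f^2\rho\,d\bmu .
\]
The same corollary and $e^{-y}-1\le-ye^{-y}$ give
\[
2F\le D-\beta I+CL^{-5/4}D+\eps^\alpha(D+P+I).
\]
By \eqref{w2} we have $D\le2\beta I+P/\beta+\CR$. Insert these three bounds into \eqref{w1}. The errors are at most $\frac12P+C(\beta^2L^{-5/4}+K_0\beta e^{-s/4})I$, together with the term containing $f$. If $C_1$ is large, we obtain
\[
\big(e^{\lambda-\tau}F\big)'+\tfrac14\beta'e^{\lambda-\tau}I\le Ce^\lambda\int\chi f^2\rho\,d\bmu .
\]
At the initial time, $e^{\lambda-\tau}F\le C$.

Since the origin is flat and $\varrho\le C|t|^{1/4}$, we have $\omega^*=O(|t|^k)$ on $\mathcal U$ for every $k$. Apply \eqref{vert} and Corollary \ref{slice} with this better error. They show that $\int_\tau^{\tau+1}|F|$ also decays faster than any power of $|t|$. Since $\lambda\le2N\tau$, there is no boundary term at $\tau=\infty$. Thus
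\begin{equation}\label{carl}
\int\beta'e^{\lambda-\tau}I\,d\tau\le C+C\int e^\lambda\int\chi f^2\rho\,d\bmu\,d\tau .
\end{equation}

4) \emph{Absorption.} For a large constant $C_2$, put $\mathcal M=\sup_{\mathcal U}|t|^{C_2}e^\lambda\rho\,\omega(X)^2$. This is finite by flatness. The weight varies by a bounded factor on $5P(X)$. So by \eqref{center}, the right side of \eqref{carl} is at most $C+e^{-N^{0.88}}\mathcal M$.

Suppose that $4P(X)$ lies in the part of $\{\chi=1\}$ covered by \eqref{carl}. Then \eqref{conv} bounds the weighted value at $X$ by $C+Ce^{-N^{0.88}}\mathcal M$. At the other points it is bounded by \eqref{floor}. Hence $\mathcal M\le C$, and on $\{d\le\varrho\}$,
\begin{equation}\label{gain}
z^2\le|t|^{-C}\exp\Big(-\lambda+\frac{d^2}{4|t|}\Big).
\end{equation}

5) \emph{The new references.} At time $t_*$, \eqref{gain} gives $|z|\le\exp(-cN^{0.98})$ on $\{d\le R-\delta\}$. Extend $\Sigma_{t_*}$ to an entire graph and evolve it by mean curvature. By \eqref{fwd}, the flow is $\exp(-cN^{0.96})$-close to this solution on $\{d\le R-2\delta\}$, up to time $0$. By Lemma \ref{fit}(ii), on $\{d\le R-3\delta\}$ and for $|t|\le1/10N$, this solution is within $N^Ce^{-N^{0.9}}$ of $\Sigma^N$ in $C^{k_0}$. This proves (A$_{10N}$).

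For $r\le1/10N$, argue in the same way at time $t=-2r^2$, where $\lambda\ge cN\log(1/r)$. On the ball $d^2\le|t|N^{0.95}\log(1/r)$, \eqref{gain} gives $|z|\le r^{cN}$. The error in \eqref{fwd} is at most $r^{cN^{0.95}}$. This proves (B$_{10N}$) and completes the induction.

6) \emph{Conclusion.} On $B_{1/4}$, the graphs $\Sigma_0^N$ and $\Sigma_0^{10N}$ differ in $C^k$ by at most $C_kN^{C_k}e^{-N^{0.9}}$. So they converge to a smooth hypersurface $\Sigma^\infty$, which contains $M_0$ near the origin. Apply Lemma \ref{const} at times $t\approx-1/2N$. The constants there tend to $\Theta(0,0)=m$, so $\mu_{0-}=m\CH^n\res\Sigma^\infty$ near the origin. Thus the origin is regular.

Finally, at time $t_*$, \eqref{gain} gives $|z|\le e^{-cN}$ on $\{d\le\frac14\}$. By \eqref{fwd}, the flow is then $e^{-cN}$-close to an exact reference on $\{d\le\frac18\}$, for $t_*\le t<0$. As $N$ runs through $10^iN_0$, this gives the exponential rate.
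\end{proof}

\section{The mass drop}\label{md}

We now derive the remaining statements of the introduction. Again $T=0$.

\begin{proof}[Proof of Theorem \ref{drop}]
The measures $\mu_{0\pm}$ are supported in $M_0$ and have bounded area ratios. By Theorem \ref{main} they give no mass to the points which are not regular. This proves the formula for $\mu_{0-}$.

Near a regular point, extend $M_0$ to an entire graph and evolve it to an exact reference $\Sigma_t$, $t\ge0$. By \eqref{fwd}, in a fixed smaller ball the flow is $e^{-c/\delta}$-close to $\Sigma_t$ for $0<t\le\delta$. By \eqref{mv} and \eqref{brakke}, there is a time in $(\delta/2,\delta)$ with
\[
\int q\,d\mu_t\le e^{-c/\delta},\qquad\int|\vec H|^2\,d\mu_t\le C/\delta .
\]
As in Lemma \ref{const}, at this time the ratios of all balls of radius at least $\delta$ are within $o(1)$ of a constant $m_\delta$. One ball of radius $\delta$ satisfies $\delta^{2-n}\int|\vec H|^2\le C\delta$. Rescale it to unit size. By Allard's compactness theorem for integral varifolds \cite{Al}, $m_\delta$ subconverges to an integer $m'$ as $\delta\to0$.

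So $\mu_{0+}=m'\CH^n\res M_0$ near the point. The integer $m'$ is locally constant, and hence constant on $\Sigma_i$. It is at most $m_i$ because $\mu_{0+}\le\mu_{0-}$.

If $m_i=1$, then $\Sigma_i$ contains a flat point, which has density one by Proposition \ref{open}. A unit regular flow is smooth near that point, so $m_i'=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{first}]
Let $x$ be a flat point. By hypothesis there are times $t_j\nearrow0$ with $\max|\mathrm{II}|\le e^{o(1)/|t_j|}$. In a fixed ball $B_r(x)$, the hypersurface $M_{t_j}$ lies within $e^{-c/|t_j|}$ of a graph with bounded curvature. By interpolation, for large $j$ its tangent planes in $B_{r/2}(x)$ are close to those of the graph. So there it is a finite disjoint union of graphs with slope at most $2$.

Apply the interior gradient and curvature estimates of Ecker and Huisken \cite[Theorems 2.1, 3.1]{EH} to each sheet. In a smaller ball, the sheets remain graphs with bounded derivatives up to time $0$. By the strong maximum principle they are still disjoint at time $0$. Hence exactly one sheet passes through $x$, and near $x$ the flow is smooth with multiplicity one.

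The first claim now follows from Proposition \ref{small}. Every $\Sigma_i$ contains a flat point, so all the $m_i$ equal $1$. The second claim follows from Theorem \ref{drop}.
\end{proof}

\end{document}
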